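\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
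\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Zcl}{Zcl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\title{Invariant Measures and Orbit Closures on Homogeneous Spaces for Subgroups with Unipotently Generated Zariski Closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a Lie group, $\Gamma$ a closed subgroup, and $W$ a subgroup such that the Zariski closure of $\Ad(W)$ is generated by unipotent elements. The group $W$ itself need not contain any. We prove that every finite $W$-invariant ergodic measure on $G/\Gamma$ is homogeneous. When $G/\Gamma$ has finite volume, we prove that every locally finite $W$-invariant ergodic measure is finite, and that every $W$-orbit closure is a homogeneous set of finite volume. This answers a question of Shah. It extends both his theorems for groups generated by unipotent elements and those of Benoist and Quint for groups with semisimple Zariski closure.
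\end{abstract}

\section{Introduction}

Ratner \cite{Ra1,Ra2} classified the invariant measures and orbit closures of connected groups generated by unipotent one-parameter subgroups. Shah \cite{Sh} extended her results to subgroups $W$, possibly discrete, in which the unipotent elements generate a Zariski dense subgroup. At the end of the introduction of \cite{Sh} he asked what happens when the unipotent elements are only required to lie in the Zariski closure of $W$. Benoist and Quint \cite{BQ1,BQ3,BQ4} gave the answer when this Zariski closure is semisimple. In this article we answer the question in general.

\bigskip\noindent{\it Notation.} Lie groups are real and second countable, but need not be connected. Let $G$ be a Lie group with Lie algebra $\fg$. We write $F^0$ for the identity component of a subgroup $F$, and $\Zcl$ for Zariski closure in $\GL(\fg)$. For a subgroup $W\subset G$, let $H_W$ be the group generated by the unipotent elements of $\Zcl(\Ad W)$. We say that $W$ is \emph{of unipotent type} if $\Ad W\subset\Zcl(H_W)$. A finite measure on $G/\Gamma$ is \emph{homogeneous} if its support is a single orbit of its stabilizer in $G$.

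\begin{theorem}\label{thm:measure}
Let $G$ be a Lie group, $\Gamma$ a closed subgroup, and $W$ a subgroup of unipotent type. Then every finite $W$-invariant $W$-ergodic measure on $G/\Gamma$ is homogeneous.
\end{theorem}

\begin{theorem}\label{thm:locfin}
Let $G$, $\Gamma$ and $W$ be as above, and suppose that $G/\Gamma$ has a finite $G$-invariant measure. Then every locally finite $W$-invariant $W$-ergodic measure on $G/\Gamma$ is finite, and hence homogeneous.
\end{theorem}

\begin{theorem}\label{thm:closure}
Under the hypotheses of Theorem~\ref{thm:locfin}, for every $x\in G/\Gamma$ there is a closed subgroup $F\supset W$ such that
\[ \cl{Wx}=Fx . \]
The orbit $Fx$ carries a finite $F$-invariant measure, and $W$ acts ergodically on it.
\end{theorem}

The main step is the following result on random walks.

\begin{theorem}\label{thm:walk}
Let $\Gamma$ be discrete, let $\mu$ be a finitely supported probability measure on $G$, and let $\Delta$ be the group generated by its support. Suppose that $H_\Delta$ is perfect and contains $\Ad\Delta$.
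\begin{enumerate}
\item[\rm 1.] Every ergodic $\mu$-stationary probability measure on $G/\Gamma$ is $\Delta$-invariant and homogeneous.
\item[\rm 2.] If $\Gamma$ is a lattice, then for every $x$ the measures $\frac1N\sum_{n<N}\mu^{*n}*\delta_x$ converge to a $\Delta$-ergodic homogeneous probability measure with support $\cl{\Delta x}$.
\end{enumerate}
\end{theorem}

We note two special cases of the first three theorems.

\begin{corollary}\label{cor:main}
{\rm 1.} If $\Gamma$ is a lattice, $W$ is of unipotent type and $W\Gamma/\Gamma$ is discrete, then $W\cap\Gamma$ has finite index in $W$.

{\rm 2.} Let $W$ be a group of affine automorphisms of $\RR^n/\ZZ^n$ such that the Zariski closure of its linear part is generated by unipotent elements. Then every orbit closure is a finite union of translates of one subtorus, and every ergodic invariant probability measure is the Haar measure of such a union.
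\end{corollary}

For the groups considered in \cite{Sh}, the finiteness assertions above are Conjecture~1.1 of that paper, which was taken up by Eskin and Margulis \cite{EMa}. For $\Zcl(\Ad W)$ semisimple, Zariski connected and without compact factors, the measure classification is in \cite{BQ3}, and the description of orbit closures, for compactly generated $W$, is in \cite{BQ4}. See \cite{BS} for weaker moment conditions and \cite{BH} for effective results in simple groups.

Beyond the semisimple case, the closest work known to us is that of Eskin and Lindenstrauss \cite{EL}. They obtain additional invariance of stationary measures when $\fg$ is the direct sum of a subalgebra on which the walk is bounded and an invariant subspace on which it is uniformly expanding. Prohaska, Sert and Shi \cite{PSS} deduced orbit closure theorems for expanding measures on semisimple groups. Such a splitting of $\fg$ need not exist here. It fails, for instance, for Zariski dense subgroups of $\SL_2(\RR)\ltimes\RR^2\subset\SL_3(\RR)\subset\SL_4(\RR)$.

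Our proofs use the theorems of Ratner and Shah, but not the classification theorems of \cite{BQ3,EL}. They do borrow several ideas. Producing invariance by comparing leafwise measures at two drifting points is the method of \cite{BQ1,BQ3}. The comparison of different futures, and the subspaces $E(b)$ of Section~\ref{sec:drift}, come from \cite{EMi,EL}. We replace the stopping times and the local limit theorem of those works by an entropy count and a coupling of futures. Section~\ref{sec:nondiv} adapts the height functions of \cite{EMa,BQ2}. Section~\ref{sec:perfect} follows the plan of \cite{MS,BQ4}, and Proposition~\ref{prop:DM} is a form of the linearization argument of \cite{DM}.

\begin{remark}
One cannot allow $\Zcl(\Ad W)$ to have a split torus as a quotient, as the geodesic flow shows. Nor can one allow a compact quotient, by the following well-known example. Let $W$ be the group of $\ZZ[\sqrt2]$-points of $\SO(x^2+y^2-\sqrt2z^2)$, acting on the torus $(\RR^3\times\RR^3)/\ZZ[\sqrt2]^3$. The orbit closure of a small nonzero vector in the factor where the form is definite is a sphere. We make no claim about stationary measures when $H_\Delta$ is not perfect.
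\end{remark}

\section{Preliminary Results}

Put $X=G/\Gamma$. Let $W$ be of unipotent type and $H=H_W$. Then $H$ is the identity component of $\Zcl(H)$. It is the product of its unipotent radical and a semisimple group without compact factors. A \emph{representation} of $H$ will mean the restriction of an algebraic representation of $\Zcl(H)$, equipped with a Euclidean norm. We write $gv$ for $\Ad(g)v$, and $V^H$ for the fixed vectors in $V$.

Call $W$ \emph{admissible} if $\Ad W\subset H$, and \emph{of perfect type} if moreover $H$ is perfect (possibly trivial). All three notions pass to the image of $W$ in $N/M$, where $N\supset W$ is a closed subgroup and $M$ is closed and normal in $N$.

For admissible $W$, let $H_1$ be the last term of the derived series of $H$, and put $W_1=W\cap\Ad^{-1}(H_1)$. The group $H/H_1$ is unipotent, and each element of $H$ lies in $H_1u_1$ for some unipotent one-parameter subgroup $\{u_t\}\subset H$. The normal subgroup $W_1$ contains a term of the derived series of $W$. So it is of perfect type, with $H_{W_1}=H_1$.

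The group $W_1$ has a finitely generated subgroup $\Delta$ with $H_\Delta=H_1$. Indeed, choose $\Delta$ with $\dim\Zcl(\Ad\Delta)$ maximal, and let $J$ be the Zariski identity component of this group. Then $W_1$ normalizes $J$ and has locally finite image in $\Zcl(H_1)/J$. By the Jordan--Schur theorem this connected perfect group is abelian, hence trivial.

Suppose that $\Gamma$ is discrete. An orbit of a subgroup which carries a finite measure invariant under that subgroup is closed \cite[Lemma~2.2]{Sh}. We call it a \emph{homogeneous set}. Such a set $Y$ has finitely many components, and we write $\nu_Y$ for its invariant probability measure. Give $X$ the metric induced by a right invariant metric on $G$. If $\fl$ is the Lie algebra of the stabilizer of $Y$, define $p_Y\in\wedge^{\dim\fl}\fl$, up to sign, by $|p_Y|=\vol(Y)$. Then $p_{gY}=\pm gp_Y$ for all $g\in G$.

\begin{theorem}[Ratner \cite{Ra1,Ra2}]\label{thm:ratner}
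Let $\Gamma$ be discrete, and let $U$ denote a nontrivial group generated by $\Ad$-unipotent one-parameter subgroups.
\begin{enumerate}
\item[\rm 1.] Every $U$-invariant ergodic probability measure is homogeneous. The set $\cE$ of all such measures, as $U$ varies, is a countable union of $G$-orbits.
\item[\rm 2.] If $\Gamma$ is a lattice, then $\cl{Ux}$ is a connected homogeneous set for every $x$.
\item[\rm 3.] If $\Gamma$ is a lattice and $u$ is $\Ad$-unipotent, then $(u^nx)_{n\ge0}$ is equidistributed for a probability measure whose support contains $x$ {\rm(see \cite[Theorem~3.2]{Sh})}.
\end{enumerate}
\end{theorem}

\begin{theorem}[Shah {\cite[Theorems~1.1 and 1.3]{Sh}}]\label{thm:shah}
Let $\Gamma$ be closed and let $W$ consist of $\Ad$-unipotent elements. Then every finite $W$-invariant ergodic measure is homogeneous. If $X$ has finite volume, then $\cl{Wx}=Fx$ for a closed subgroup $F\supset W$, and $W$ is ergodic for a locally finite $F$-invariant measure on $Fx$.
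\end{theorem}

\begin{theorem}[Dani; see {\cite[Theorem~6.1]{DM}}]\label{thm:dani}
Let $\Gamma$ be a lattice in a connected Lie group, $K\subset X$ compact and $\eps>0$. There is a compact set $K'$ such that $|\{t\in[0,T]:u_tx\in K'\}|\ge(1-\eps)T$ for all $x\in K$, all $T>0$ and all $\Ad$-unipotent one-parameter subgroups $\{u_t\}$.
\end{theorem}

\begin{lemma}[Dani {\cite[Corollary~2.6]{D}}]\label{lem:borel}
If $W$ is of unipotent type and $V$ is a representation of $H$, then every finite $W$-invariant measure on $\PP(V)$ is supported on $\PP(V^H)$.
\end{lemma}

\begin{claim}\label{claim:reduce}
In Theorems~\ref{thm:measure}--\ref{thm:closure} we may assume that $\Gamma$ is discrete and that $W$ is countable and admissible.
\end{claim}

\begin{proof}
Apply Lemma~\ref{lem:borel} to the equivariant map $g\Gamma\mapsto g\,\mathrm{Lie}(\Gamma)$, and put $N=N_G(\Gamma^0)$. In Theorem~\ref{thm:measure} we find that, after conjugating $\Gamma$, the measure lives on $N/\Gamma$ and $W\subset N$. In the other two theorems $W$ acts trivially on $G/N$, so we may work in one fibre of $X\to G/N$. The fibres have finite volume \cite[Lemma~1.6]{R}. Now replace $G$ by $N/\Gamma^0$, and $W$ by a countable dense subgroup.

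The normal subgroup $W^+=W\cap\Ad^{-1}(H)$ has finite index and is admissible. A finite ergodic measure or an orbit closure for $W$ is made of finitely many $W$-translates of one for $W^+$. Suppose that the latter is homogeneous and $W^+$-ergodic, with stabilizer $L$. By Zariski density $W$ normalizes $L^0$, so the former is homogeneous under $WL^0$. The finiteness in Theorem~\ref{thm:locfin} will follow from Corollary~\ref{cor:finite}, applied to $W^+$.
\end{proof}

From now on $\Gamma$ is discrete. Let $\mu$ and $\Delta$ be as in Theorem~\ref{thm:walk}, let $\cA=\supp\mu$, and let $g_n$ be a product of $n$ independent elements with law $\mu$. Let $V$ be a representation of $H=H_\Delta$. By Furstenberg and Kifer \cite{FK}, for each $v\neq0$ the sequence $\frac1n\log|g_nv|$ converges almost surely to a constant $\lambda(v)$. The largest value of $\lambda(v)$ is the maximum of the top exponents of the composition factors of $V$. The conditions $\lambda(v)<\lambda$ and $\lambda(v)\le\lambda$ define submodules $V^{<\lambda}$ and $V^{\le\lambda}$, and all nonzero vectors of $V/V^{<\lambda}$ have exponent at least $\lambda$.

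\begin{lemma}\label{lem:expand}
We have $V^{<0}=0$ and $V^{\le0}=V^H$. In particular $V/V^H$, and $V/V^{<\lambda}$ for $\lambda>0$, have no nonzero fixed vector. If $V^H=0$, there are $\kappa,C>0$ such that
\[ \PP\bigl(|g_nv|\le e^{\kappa n}|v|\bigr)\le Ce^{-\kappa n}\qquad(v\ne0,\ n\ge0). \]
\end{lemma}

\begin{proof}
A nontrivial irreducible representation of $H$ factors through a semisimple group without compact factors, so its top exponent is positive \cite{F}. Thus $H$ acts unipotently on $V^{\le0}$, hence trivially because it is perfect. If $V^H=0$, then $\log(|av|/|v|)$ has positive mean for every stationary measure on $\PP(V)$ \cite{FK}. By compactness there is $m$ with $\EE\log(|g_mv|/|v|)\ge1$ for all $v\neq0$. Now apply Azuma's inequality.
\end{proof}

\section{Additional Invariance of Stationary Measures}\label{sec:drift}

\noindent{\it Notation.} Keep $\mu,\cA,\Delta,H$ as above. Let $k=\dim G$ and $\fz=\fg^H$, and let $Z$ be the connected subgroup with Lie algebra $\fz$. It commutes with $\Delta$. Let $R\ge2$ bound the norms of $\Ad a^{\pm1}$ for $a\in\cA$.

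Let $\omega=(\omega_j)_{j\in\ZZ}$ be independent with law $\mu$, and let $b=(\omega_j)_{j\le0}$ be its \emph{past}. Define $g_n$ for $n\in\ZZ$ by $g_0=e$ and $g_n=\omega_ng_{n-1}$. Let $b_n$ be the past of the sequence shifted by $n$.

Let $\nu$ be a $\mu$-stationary probability measure on $X$. The limit $\nu_b=\lim_n g_{-n}^{-1}\nu$ exists almost surely, its mean is $\nu$, and $g_n\nu_b=\nu_{b_n}$ \cite[Chapter~2]{BQ5}. Given $\omega$, choose $x$ with law $\nu_b$ and put $x_n=g_nx$. The law of $(\omega,x)$ is invariant under the map $T$ which shifts $\omega$ and sends $x$ to $x_1$. If $\nu$ is ergodic, so is $T$.

Let $\fg=\bigoplus\fg_\lambda(\omega)$ be the Oseledets splitting, and put
\[ E_\lambda(b)=\fg_\lambda(\omega)\cap\fg^{\le\lambda},\qquad E(b)=\bigoplus_{\lambda>0}E_\lambda(b). \]
The space $E_\lambda(b)$ consists of the $v\in\fg^{\le\lambda}$ with $\limsup\frac1n\log|g_{-n}v|\le-\lambda$. So it depends only on $b$, and $[E_\lambda,E_{\lambda'}]\subset E_{\lambda+\lambda'}$. Since $g_{-n}$ contracts $E(b)$, the group $\exp E(b)$ is simply connected, nilpotent and $\Ad$-unipotent. By Poincar\'e recurrence it acts freely at $\nu_b$-almost every point.

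\begin{proposition}\label{prop:drift}
Suppose that $\nu$ gives measure zero to every $Z$-orbit. Then there are connected subgroups $U_{b,x}\subset\exp E(b)$, nontrivial with positive probability, and a disintegration $\nu_b=\int\rho_{b,x}\,d\nu_b(x)$ into conditional measures, such that $\rho_{b,x}$ is $U_{b,x}$-invariant and ergodic. Moreover $U_{b_n,x_n}=g_nU_{b,x}g_n^{-1}$ and $\rho_{b_n,x_n}=g_n\rho_{b,x}$.
\end{proposition}

The proof occupies the rest of this section.

\subsection*{Leafwise measures}

Let $\sigma_{b,x}$ be the leafwise measure of $\nu_b$ along $\exp E(b)$; see \cite[Section~6]{EiL} and \cite{BQ3}. It is a Radon measure on this group, defined up to a scalar, with $e$ in its support. We regard it as a measure on $\fg$ and normalize it by a fixed bump function at $0$. On a set of full measure,
\begin{equation}\label{eq:leaf}
\sigma_{b,x}\propto\sigma_{b,ux}\,u\quad(u\in\exp E(b)),\qquad \sigma_{b_n,x_n}\propto g_n\sigma_{b,x}g_n^{-1}.
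\end{equation}
Put $U_{b,x}=\{u\in\exp E(b):\sigma_{b,x}u\propto\sigma_{b,x}\}$.

This group is almost surely connected. Otherwise the least norm of $\log u$, for $u$ outside its identity component, would tend to $0$ along the backward orbit, contrary to Poincar\'e recurrence. The constant of proportionality is a character of $U_{b,x}$, and it is trivial. Otherwise the norm of its differential would tend to infinity along the backward orbit.

Thus $\sigma_{b,x}$ is an integral of Haar measures on cosets $uU_{b,x}$. By \eqref{eq:leaf} we have $U_{b,ux}=uU_{b,x}u^{-1}$. So, locally, $\nu_b$ is an integral of Haar measures on orbits $U_{b,y}y$, and $U_{b,\cdot}$ is constant on each of them. Hence the conditional measure of $\nu_b$ on a level set of $U_{b,\cdot}$ is invariant under the corresponding group. Let $\rho_{b,x}$ be its ergodic component at $x$. It remains to show that $U_{b,x}$ is nontrivial with positive probability.

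\subsection*{Measures of boxes}

Fix a small $r>0$ such that, on the ball of radius $2Rr$ in $\fg$, the map $\exp$ is injective, the Campbell--Hausdorff series converges, and $|\log(e^ue^{-v})|\le2|u-v|$. A \emph{box} is a set $D\subset\fg$ defined by finitely many conditions $|gv|<r_g$, with $g\in G$ and $0<r_g\le r$, one of which has $g=e$.

\begin{lemma}\label{lem:box}
Let $D,D'$ be boxes with $D\subset tD'$, where $t\ge1$. For every probability measure $\rho$ on $X$ and every Borel set $A$,
\[ \int\frac{\rho(A\cap e^Dx)}{\rho(e^{D'}x)}\,d\rho(x)\le Ct^k\rho(A), \]
where $C$ depends only on $k$.
\end{lemma}

\begin{proof}
As $D=-D$, the left side equals $\int_A\int_{e^Dy}\rho(e^{D'}x)^{-1}\,d\rho(x)\,d\rho(y)$. Divide the convex set $D$ into at most $Ct^k$ parts, in each of which $u-v\in D/(2t)$. The Campbell--Hausdorff series commutes with automorphisms, so $e^ue^{-v}\in e^{D'}$ for $u,v$ in the same part. Each resulting part of $e^Dy$ therefore lies in $e^{D'}x$ for each of its points $x$. It contributes at most $1$ to the inner integral.
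\end{proof}

Put $\phi(D)=-\log\nu_b(e^Dx)$, which is almost surely finite. By Jensen's inequality, for $D'\subset D\subset tD'$ the average over $x$ satisfies
\begin{equation}\label{eq:jensen}
0\le\EE_x[\phi(D')-\phi(D)]\le k\log t+\log C.
\end{equation}
For an interval $I\ni0$ let $B_I=\{v:|g_nv|<r\text{ for all }n\in I\}$, and put
\[ h_N=\EE[\phi(B_{[0,N]})-\phi(B_{\{0\}})]. \]
We have $\phi(B_{[-M,N]})=\phi(B_{[0,M+N]})\circ T^{-M}$. Since an integrable coboundary has mean zero, it follows that
\begin{equation}\label{eq:back}
\EE[\phi(B_{[-M,N]})-\phi(B_{[0,N]})]=h_{M+N}-h_N .
\end{equation}

\begin{lemma}\label{lem:entropy}
There is $c>0$ such that $h_N\ge cN$ for all large $N$.
\end{lemma}

\begin{proof}
Write $\|v\|$ for the distance from $v$ to $\fz$, so that $|av-v|\le2R\|v\|$ for $a\in\cA$. Let $\kappa$ be given by Lemma~\ref{lem:expand} for $\fg/\fz$. Fix a small $\eps>0$ and a compact set $K$ with $\nu(K)>1/2$. Let $\mathcal G_N$ be the event that, for every $i\le0$, there is $j\in[i,i+\eps(N+|i|)]$ with $x_j\in K$. By the ergodic theorem, $\PP(\mathcal G_N)>1/2$ for large $N$.

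For a large $n$, choose $y_{-n}$ with law $\nu$, independently of $(\omega,x)$, and put $y_j=g_jg_{-n}^{-1}y_{-n}$. Suppose that $\mathcal G_N$ holds and that $y_0=e^vx$ with $v\in B_{[0,N]}$. Put $v_j=g_jv$, so that $y_j=e^{v_j}x_j$. We claim that, outside an event whose probability tends to $0$ as $n\to\infty$, there is $i\in[-n,0]$ with
\[ \|v_i\|\ge c_0e^{-\eps|i|}\qquad\text{and}\qquad|v_j|\le2Rr\quad(i\le j\le N), \]
where $c_0\in(0,1)$ depends only on $\eps,r,R$.

Indeed, if $|v_{i_0}|>2r$ for some $i_0\in[-n,0]$, take $i_0$ maximal. Then $r\le|v_{i_0}-v_0|\le2R\sum_{i_0\le i<0}\|v_i\|$, which provides $i$. Otherwise take $i=-n$. The pair $(x_{-n},y_{-n})$ has law $\nu\otimes\nu$, and this measure gives no mass to $\{(x,y):y\in Zx\}$. So the probability that the pair differs by some $e^u$ with $|u|\le2r$ and $\|u\|\le e^{-\eps n}$ tends to $0$. This proves the claim.

Take the time $j$ which $\mathcal G_N$ provides for this $i$. Then $x_j\in K$, $N-j\ge(1-\eps)(N+|i|)$, and $\|v_j\|\ge c_0(eR)^{-\eps(N+|i|)}$. For small $\eps$ and large $N$ this gives
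\[ \|v_N\|<r\le e^{\kappa(N-j)}\|v_j\|. \]
Given $x_j\in K$ and $y_j$, the number of possible $v_j$ is bounded in terms of $K$. The letters after time $j$ are independent of $(x_j,y_j)$. By Lemma~\ref{lem:expand}, the total probability of these events is at most $C\sum_{j\le\eps N}e^{-\kappa(N-j)}\le C'e^{-\kappa N/2}$.

Given $(\omega,x)$, the law of $y_0$ is $g_{-n}^{-1}\nu$, which tends to $\nu_b$. As $e^{B_{[0,N]}}x$ is open, Fatou's lemma gives
\[ \EE\bigl[1_{\mathcal G_N}\,\nu_b(e^{B_{[0,N]}}x)\bigr]\le C'e^{-\kappa N/2}. \]
Thus $\phi(B_{[0,N]})\ge\kappa N/4$ with probability at least $1/3$ for large $N$. The lemma follows.
\end{proof}

\subsection*{Matching of futures}

By Oseledets' theorem there are numbers $\xi=\xi_N\to\infty$, with $\xi=o(N)$, such that $\omega$ is \emph{regular} with probability tending to $1$. Here regular means that for $0\le n\le2N$ the Oseledets projections at time $n$ have norm at most $e^\xi$, and
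\[ e^{\lambda n-\xi}|v|\le|g_nv|\le e^{\lambda n+\xi}|v|\qquad(v\in\fg_\lambda(\omega)). \]

\begin{lemma}\label{lem:couple}
Fix $\eps\in(0,1)$. For each large $N$ there are random sequences $\omega^0,\dots,\omega^k$, with a common past $b$ and each with law $\mu^{\otimes\ZZ}$, such that as $N\to\infty$:
\begin{enumerate}
\item[\rm 1.] the joint law of their futures tends weakly to the product law;
\item[\rm 2.] with probability tending to $1$, for all $i$ and all $n\in[\eps N,N]$, the restriction of $g^i_n(g^0_n)^{-1}$ to $E(b^0_n)$ is within $o(1)$ of the inclusion map.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n_0=\lfloor\eps N\rfloor$. Write the maps $e^{-\lambda n_0}g_{n_0}:E_\lambda(b)\to\fg$, for $\lambda>0$, as matrices in orthonormal bases depending measurably on $b$. Let $\chi$ be the list of their entries, rounded to multiples of $e^{-6\xi}$. If some entry exceeds $e^\xi$ in absolute value, let $\chi$ be a dummy symbol instead. Then $\chi$ has entropy $O(\xi)$.

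Choose $m\to\infty$ with $m\xi=o(N)$, and divide $[1,n_0]$ into blocks of length $m$. By the chain rule, there is a block $[p+1,p+m]$ whose mutual information with $\chi$, conditionally on $b_p$, is $O(m\xi/n_0)=o(1)$.

Let the $\omega^i$ agree with $\omega$ outside $[p+1,n_0]$. On that interval, sample them independently from the conditional law given $(b_p,\chi)$. Each $\omega^i$ has law $\mu^{\otimes\ZZ}$. By Pinsker's inequality, the joint law of their blocks $[p+1,p+m]$ is within $o(1)$ of the product law.

Suppose that $\omega^0$ is regular, $n_0\le n\le2N$ and $v\in E_\lambda(b)$. The vector $g^i_{n_0}v-g^0_{n_0}v$ lies in $\fg^{\le\lambda}$ and has norm $O(e^{\lambda n_0-6\xi}|v|)$. The common product of the letters from $n_0+1$ to $n$ has norm $O(e^{\lambda(n-n_0)+3\xi})$ on $\fg^{\le\lambda}$. Hence $|g^i_nv-g^0_nv|=O(e^{-2\xi}|g^0_nv|)$. Summing over $\lambda$ gives $|g^i_nv-g^0_nv|=O(e^{-\xi}|g^0_nv|)$ for all $v\in E(b)$. Finally, shift all the sequences by $p$.
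\end{proof}

\begin{lemma}\label{lem:direction}
With probability tending to $1$, the following holds for all $n\in[\eps N,N]$. Suppose that $|v|\le e^{-\eps N}$ and $|g^i_nv|\le1$ for $1\le i\le k$. Then
\[ d(v,\fg^{<\lambda})\le e^{-\lambda n+o(N)}\ \text{ for each exponent }\lambda>0,\qquad d\bigl(g^i_nv,E(b^i_n)\bigr)=o(1)\ \text{ for }1\le i\le k. \]
\end{lemma}

\begin{proof}
The space $S(\omega)=\bigoplus_{\lambda'<\lambda}\fg_{\lambda'}(\omega)$ depends only on the future and contains $\fg^{<\lambda}$. It almost surely omits any given vector outside $\fg^{<\lambda}$. So for $k$ independent futures these spaces intersect exactly in $\fg^{<\lambda}$.

Our futures have fixed marginals. By Lemma~\ref{lem:couple}(1) and Lusin's theorem, the joint law of the $S(\omega^i)$ tends to the product law. Hence, with probability tending to $1$,
\[ d(v,\fg^{<\lambda})\le e^\xi\max_{1\le i\le k}d(v,S(\omega^i))\qquad\text{for all }v. \]
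We may also suppose that all the $\omega^i$ are regular. Then $|g^i_nv|\le1$ gives $d(v,S(\omega^i))=O(e^{-\lambda n+2\xi})$, which proves the first assertion.

Now write $v=v_0+\sum_{\lambda>0}v_\lambda$, with $v_0\in\fz$, $|v_0|\le e^{-\eps N}$, $v_\lambda\in\fg^{\le\lambda}$ and $|v_\lambda|\le e^{-\lambda n+o(N)}$. The vector $v_0$ is fixed. In the splitting of $\omega^i$, each $v_\lambda$ is the sum of a vector in $E_\lambda(b)$ and of components with smaller exponents. The images of these components under $g^i_n$ are exponentially small, since $n\ge\eps N$.
\end{proof}

\noindent{\bf Completion of the proof of the proposition.}
Let $\lambda_1$ be the least positive exponent, so that $\fg^{<\lambda_1}=\fz$. Fix $\alpha>0$ with $R^\alpha<e^{\lambda_1/2}$, and put $M=\lfloor\alpha N\rfloor$. By Lemma~\ref{lem:entropy} and telescoping, there is $c_1>0$ such that $h_{N+M}-h_N\ge4c_1N$ for infinitely many $N$. We consider only these $N$. Let $\eps$ be small in terms of $c_1$, $k$ and $R$.

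Take the sequences of Lemma~\ref{lem:couple}, and choose $x$ with law $\nu_b$, independently of the futures. Writing $B^i_I$ for the boxes of $\omega^i$, put
\[ D_n=e^{-\eps N}B^0_{[0,N]}\cap\bigcap_{i=1}^kB^i_{[0,n]}\qquad(0\le n\le N). \]
Then $D_0=e^{-\eps N}B^0_{[0,N]}$ and $D_{n+1}\subset D_n\subset RD_{n+1}$.

On the event of Lemma~\ref{lem:direction}, every $v\in D_N$ satisfies
\[ |g_{-m}v|\le|v|+2R^m\,d(v,\fz)<r\qquad(0\le m\le M). \]
So $D_N\subset B^0_{[-M,N]}$ on this event, which does not involve $x$. By \eqref{eq:jensen} and \eqref{eq:back},
\[ \EE[\phi(D_N)-\phi(D_0)]\ge h_{N+M}-h_N-k\eps N-o(N)\ge2c_1N. \]
Each increment $\EE[\phi(D_{n+1})-\phi(D_n)]$ is bounded in terms of $k$ and $R$. So one of them, with $n\in[\eps N,N)$, is at least $c_1$. Fix this $n$ and put $q=\nu_b(e^{D_{n+1}}x)/\nu_b(e^{D_n}x)$. Then $\EE[-\log q]\ge c_1$, and $\EE[1/q]\le CR^k$ by Lemma~\ref{lem:box}. Since $-\log q\le(1-q)/\sqrt q$, the Cauchy--Schwarz inequality gives $\EE[1-q]\ge c_2$, where $c_2>0$ does not depend on $N$.

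Choose $y$ according to the normalized restriction of $\nu_b$ to $e^{D_n}x$. By Lemma~\ref{lem:box}, the law of $y$ given the sequences is at most $C\nu_b$. With probability at least $c_2$ we have $y=e^vx$ with $v\in D_n\setminus D_{n+1}$. In that case
\begin{equation}\label{eq:size}
|g^0_nv|\le e^{-\eps N}\qquad\text{and}\qquad r/R\le|g^i_nv|<r\ \text{ for some }i\ge1.
\end{equation}

Suppose now that $U_{b,x}$ is almost surely trivial. Choose a compact set $\cK$ of pairs $(b,x)$ on which $E(b)$ and $\sigma_{b,x}$ are continuous, the first relation in \eqref{eq:leaf} holds, and $U_{b,x}$ is trivial. Each $(b^j_n,g^j_nx)$ has the law of $(b,x)$, and each $(b^j_n,g^j_ny)$ has at most $C$ times this law. So if $\cK$ has measure close enough to $1$, all these $2k+2$ points lie in $\cK$ with probability greater than $1-c_2/2$.

For each large $N$, pick an outcome for which they lie in $\cK$ and for which \eqref{eq:leaf}, \eqref{eq:size} and the events of Lemmas~\ref{lem:couple} and \ref{lem:direction} hold. Pass to a subsequence along which $i$ is constant and all the points converge. By \eqref{eq:size}, the points $(b^0_n,g^0_nx)$ and $(b^0_n,g^0_ny)$ have the same limit. So their leafwise measures have a common limit $\sigma$. By \eqref{eq:leaf} and Lemma~\ref{lem:couple}(2), the leafwise measures at $(b^i_n,g^i_nx)$ and $(b^i_n,g^i_ny)$ also tend to $\sigma$.

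By \eqref{eq:size} and Lemma~\ref{lem:direction}, the last two points tend to points $(b^*,x^*)$ and $(b^*,ux^*)$ of $\cK$, with $e\ne u\in\exp E(b^*)$. Thus $\sigma_{b^*,x^*}=\sigma_{b^*,ux^*}$, and \eqref{eq:leaf} gives $u\in U_{b^*,x^*}$. This is a contradiction. \qed

\section{Proofs of Theorem~\ref{thm:walk}(1) and Theorem~\ref{thm:measure}}

Both proofs are by induction on $\dim G$. They share the following step.

\begin{lemma}\label{lem:descent}
Let $\eta$ be an ergodic probability measure on $\cE$ which is either $\mu$-stationary, with $\mu$ as in Theorem~\ref{thm:walk}, or invariant under an admissible group $W$. Suppose that the corresponding theorem holds in smaller dimension. Then $\int\rho\,d\eta(\rho)$ is homogeneous, and invariant under the acting group.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:ratner}(1), $\eta$ lives on one $G$-orbit. The Lie algebra of the stabilizer of $\rho$ is almost surely $H$-invariant. In the invariant case this is Lemma~\ref{lem:borel}. In the stationary case the law of $\pm p_{\supp\rho}$ is stationary, and by Lemma~\ref{lem:expand} every vector which is not fixed escapes to infinity.

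By ergodicity this Lie algebra is almost surely constant. Let $\rho_0$ be typical, with stabilizer $S$, and put $N=N_G(S^0)$. Then $N$ contains the acting group, and $\eta$ lives on $N\rho_0\cong(N/S^0)/(S/S^0)$. As $\dim S>0$, the induction hypothesis shows that $\eta$ is invariant and homogeneous under some $L/S^0$. The barycentre of $\eta$ is then $L$-invariant and lives on one $L$-orbit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}(1)]
Let $\nu$ be ergodic and stationary. Suppose first that it gives no mass to $Z$-orbits. In Proposition~\ref{prop:drift}, $U_{b,x}$ is then almost surely nontrivial, since $T$ is ergodic. The law of $\rho_{b,x}$ is an ergodic stationary measure on $\cE$ with barycentre $\nu$. So Lemma~\ref{lem:descent} applies.

Otherwise there are finitely many $Z$-orbits of maximal mass. By stationarity $\Delta$ permutes them, and by ergodicity they carry $\nu$. Almost every $x$ is generic, in the sense that $\frac1N\sum_{n<N}\mu^{*n}*\delta_x\to\nu$. If $z\in Z$ and both $x$ and $zx$ are generic, then $z\nu=\nu$, because $Z$ commutes with $\Delta$. Let $C$ be the stabilizer of $\nu$ in $Z$. It follows that $\nu$ is the average of the $C$-invariant probability measures on finitely many $C$-orbits. The group $\Delta$ commutes with $C$ and permutes these orbits transitively. So $\nu$ is invariant and homogeneous under $\Delta C$.
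\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
By Claim~\ref{claim:reduce}, $W$ is countable and admissible. Let $\nu$ be an invariant ergodic probability measure. Let $Z$ be the connected group with Lie algebra $\fg^{H_1}$; it is normalized by $W$.

Suppose that $\nu(Zx)>0$ for some $x$. Then $\nu$ lives on $WZx$, which is a homogeneous space of the Lie group $W\ltimes Z$, where $W$ is given the discrete topology. In this group the elements of $W$ are $\Ad$-unipotent, because $H/H_1$ is unipotent. So Theorem~\ref{thm:shah} applies.

Suppose now that all $Z$-orbits are null. Let $\Delta$ range over the finitely generated subgroups of $W_1$ with $H_\Delta=H_1$. These form a countable directed family which is invariant under conjugation by $W$. By Theorem~\ref{thm:walk}(1), the $\Delta$-ergodic component $\nu_{\Delta,x}$ of $\nu$ at $x$ is homogeneous. Let $\fl_\Delta(x)$ be the Lie algebra of its stabilizer, that is, the tangent space of its support.

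The space $\fl_\Delta(x)$ increases with $\Delta$, and the union $\fl(x)$ satisfies $\fl(wx)=w\fl(x)$. By Lemma~\ref{lem:borel} and ergodicity, $\fl(x)$ is almost everywhere equal to a fixed $\fl$. Since $\nu\{\fl_\Delta=\fl\}$ tends to $1$ as $\Delta$ increases, $\nu$ is invariant under $\exp\fl$.

Apply Proposition~\ref{prop:drift} to one $\Delta$, so that $\nu_b=\nu$. Almost surely $\nu_{\Delta,x}=\lim\frac1N\sum_{n<N}\delta_{x_{-n}}$, and this limit is constant along the orbits of $\exp E(b)$. Hence $\nu_{\Delta,y}=\nu_{\Delta,x}$ for $\rho_{b,x}$-almost every $y$. Therefore $U_{b,x}x\subset\supp\nu_{\Delta,x}$, and $\fl$ contains nonzero $\ad$-nilpotent elements.

Thus the $\Ad$-unipotent one-parameter subgroups which preserve $\nu$ generate a nontrivial group $U$, normalized by $W$. The $U$-ergodic decomposition of $\nu$ is a $W$-invariant ergodic measure on $\cE$. Lemma~\ref{lem:descent} completes the proof.
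\end{proof}

\section{Nondivergence and Proof of Theorem~\ref{thm:locfin}}\label{sec:nondiv}

\noindent{\it Notation.} From now on $\Gamma$ is a lattice. Let $\bar\fg$ be the quotient of $\fg$ by its largest amenable ideal. The image $\bar\Gamma$ of $\Gamma$ in $\Aut(\bar\fg)$ is a lattice, and the natural map $\pi:X\to\Aut(\bar\fg)/\bar\Gamma$ is proper (see \cite[Chapter~8]{R} and \cite{BQ2}). The connected group $H$ acts on $\pi(X)$. For $F\subset H$ and $K\subset X$, put $F[K]=\pi^{-1}(F\pi(K))$. Let $P$ be the Markov operator of $\mu$.

\begin{proposition}\label{prop:nondiv}
Let $\mu$ be as in Theorem~\ref{thm:walk} and $H=H_\Delta$. For every compact $K$ and $\eps>0$ there is a compact $K'$ such that
\[ \liminf_N\frac1N\sum_{n<N}\mu^{*n}*\delta_x(K')\ge1-\eps\qquad\text{for all }x\in H[K]. \]
\end{proposition}

\begin{proof}
We pass to $\pi(X)$, to a finite cover, and to irreducible factors. So we may assume that $G$ is connected, adjoint and semisimple, and that $\Gamma$ is irreducible and not cocompact. There is then a representation $V$, and an equivariant family of closed discrete sets $\cV(x)\subset V\setminus\{0\}$, such that $x\to\infty$ exactly when $\min_{v\in\cV(x)}|v|\to0$. It is obtained as follows.

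In real rank one, take the vectors in an exterior power of $\fg$ attached to the unipotent radicals of the cusps \cite{GR}. Up to sign, at most one vector of $\cV(x)$ is shorter than a certain constant. Put $n(v)=1$.

In higher rank $\Gamma$ is arithmetic \cite{M}, so a finite cover of $X$ maps properly and equivariantly to the space of unimodular lattices in some $\RR^d$. Take the vectors $v\in\wedge^i\RR^d$ of the primitive sublattices of rank $0<i<d$. Put $n(v)=i(d-i)$.

For a vector $v$ in any representation $V$ of $H$, put
\[ |v|_\lambda=d(v,V^{<\lambda}),\qquad N_t(v)=\max_\lambda e^{\lambda t}|v|_\lambda\quad(t\in\RR), \]
where $\lambda$ runs through $0$ and the finitely many values of $\lambda(\cdot)$ on $V$. The norm $N_t$ increases with $t$. It equals $|v|$ if $t\le0$ or $v\in V^H$, and for $v\notin V^H$ it tends to infinity with $t$. For a large constant $A$ put
\[ \psi_t(v)=-\log N_t(v)-An(v),\qquad\Phi_t(x)=\max_{v\in\cV(x)}\psi_t(v). \]
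Call $v\in\cV(x)$ a \emph{candidate} if $\psi_t(v)\ge\max(\Phi_t(x),0)-A/2$.

\begin{claim}
For large $A$, the number of candidates is bounded independently of $A$, $x$ and $t\ge0$.
\end{claim}

This is clear in rank one. In higher rank we use a version of the main inequality of \cite{BQ2}. First, $N_t(v\otimes v')\asymp N_t(v)N_t(v')$, uniformly in $t\ge0$. For the upper bound, write $v=\sum v_\lambda$ with $v_\lambda\in V^{\le\lambda}$ and $|v_\lambda|\le|v|_\lambda$, and likewise for $v'$. For the lower bound, note that nonzero pure tensors in $V/V^{<\lambda}\otimes V'/V'^{<\lambda'}$ have exponent at least $\lambda+\lambda'$. By compactness $|v\otimes v'|_{\lambda+\lambda'}\ge c|v|_\lambda|v'|_{\lambda'}$.

Second, equivariant linear maps are bounded for $N_t$, uniformly in $t\ge0$. For decomposable $u,v,w$ of given degrees, comultiplication in the first factor followed by multiplication is an equivariant linear map sending $(u\wedge v)\otimes(u\wedge w)$ to $\pm u\otimes(u\wedge v\wedge w)$. Therefore
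\[ N_t(u)\,N_t(u\wedge v\wedge w)\le C\,N_t(u\wedge v)\,N_t(u\wedge w). \]
So for two distinct primitive sublattices of the same rank, the sum of the values of $\psi_t$ increases by at least $2A-\log C$ when we pass to their intersection and saturated sum. Here $\psi_t=0$ in ranks $0$ and $d$. If $A>\log C$, they cannot both be candidates. The claim follows.

\medskip
Let $R$ bound the norms of $\cA^{\pm1}$ on $V$, and let $\lambda_1$ be the least positive value of $\lambda(\cdot)$. There are $c,C>0$ such that, for each $m$ and $v$,
\begin{equation}\label{eq:shift}
\log N_t(g_mv)\ge\log N_{t+\tau}(v)-\theta_m(t)\qquad(t\ge0),
\end{equation}
always with $\tau=-Cm$, and with $\tau=cm$ outside an event of probability $O(e^{-cm})$. Here $\theta_m\ge0$ is an integrable function on $[0,\infty)$ which does not depend on $v$.

Indeed, if the maximum defining $N_{t+\tau}(v)$ is attained at some $\lambda>0$, then \eqref{eq:shift} holds without error term, by Lemma~\ref{lem:expand} for $V/V^{<\lambda}$. If it is attained at $\lambda=0$, then $d(v,V^H)\le e^{-\lambda_1(t+\tau)}|v|$. In that case
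\[ |g_mv|/|v|\ge\max\bigl(R^{-m},\,1-2R^me^{-\lambda_1(t-Cm)}\bigr). \]

Fix $m$ so large that the exceptional events of all the candidates have total probability at most $\delta$, where $(1-\delta)c-\delta C\ge c/2$. Then take $A\ge4m\log R$ so large that the claim holds and that no vector of $\cV(y)$, for $y\in K$, is shorter than $e^{-A}$. For a large $\Theta$ put
\[ \varphi(s)=\min(1,s^+/\Theta),\qquad F_x(t)=\varphi(\Phi_t(x)),\qquad f(x)=\int_0^\infty F_x(t)\,dt. \]
If $x\in H[K]$, the $H$-fixed vectors of $\cV(x)$ are those of a point of $K$. So $F_x(t)=0$ for large $t$, and $f(x)<\infty$.

We have $|\psi_t(g_mv)-\psi_t(v)|\le m\log R$. So if $\Phi_t(g_mx)>0$, this maximum is attained at $g_mv$ for a candidate $v$. By \eqref{eq:shift},
\[ \EE F_{g_mx}(t)\le(1-\delta)F_x(t+cm)+\delta F_x(t-Cm)+\theta_m(t)/\Theta . \]
The function $F_x$ is decreasing, constant for $t\le0$, and $O(1/\Theta)$-Lipschitz. Integrating over $t\ge0$, we obtain
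\[ P^mf(x)\le f(x)-\tfrac12cm\,F_x(0)+C_m/\Theta , \]
where $C_m$ does not depend on $\Theta$. Sum this inequality along the walk. It shows that the Ces\`aro averages of $\EE F_{g_nx}(0)$ have upper limit at most $2C_m/(cm\Theta)$, which is less than $\eps$ for large $\Theta$. Finally, $F_y(0)=1$ outside the compact set $\{y:\Phi_0(y)\le\Theta\}$.
\end{proof}

\begin{corollary}\label{cor:finite}
Let $W$ be countable and admissible, and let $K$ be compact.
\begin{enumerate}
\item[\rm 1.] Given $w\in W$ and $\eps>0$, there is a compact $K'$ such that, for each $x\in K$, the set of $n\ge0$ with $w^nx\in H_1[K']$ has lower density at least $1-\eps$.
\item[\rm 2.] Every locally finite $W$-invariant measure $\sigma$ on $X$ satisfies $\sigma(WK)<\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that $H_1\subset F\lhd F'=F\{u_t\}\subset H$, with $\{u_t\}$ unipotent, and that $\Ad w\in Fu_1$. If $x\in F'[K]$, then $\pi(x)\in Fu_sy$ for some $s\in\RR$ and $y\in\pi(K)$. Hence $\pi(w^nx)\in Fu_{n+s}y$. Take the compact set given by Theorem~\ref{thm:dani} and thicken it by $u_{[-1,0]}$. We get a compact $K'$, independent of $x$, such that $w^nx\in F[K']$ for a set of $n$ of lower density at least $1-\eps$. With $F=H_1$ this proves (1).

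By Fatou's lemma and invariance, it also gives $\sigma(F[K'])\ge(1-\eps)\sigma(F'[K])$. The image of $W$ in the unipotent group $H/H_1$ is Zariski dense. Refining the lower central series, we obtain a finite chain of such pairs $F\lhd F'$ from $H_1$ to $H$, with all the elements $w$ in $W$. In the same way, Proposition~\ref{prop:nondiv} for a finitely generated $\Delta\subset W_1$ bounds $\sigma(H_1[K''])$ by twice the measure of a compact set, for any compact $K''$. Thus $\sigma(WK)\le\sigma(H[K])<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:locfin}]
An ergodic measure lives on $WK$ for any compact $K$ of positive measure. This set is the $W^+$-saturation of a compact set, with $W^+$ as in Claim~\ref{claim:reduce}. So the measure is finite by Corollary~\ref{cor:finite}(2), and homogeneous by Theorem~\ref{thm:measure}.
\end{proof}

\section{Orbit Closures for Groups of Perfect Type}\label{sec:perfect}

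\noindent{\it Notation.} In this section $W$ is countable and of perfect type, and $H=H_W$ has Lie algebra $\fh$. Let $\mu$ be finitely supported on $W$ with $H_\Delta=H$. Let $\cS$ be the space of $W$-invariant ergodic probability measures on $X$, with the weak topology. By Theorem~\ref{thm:measure} we may identify its elements with homogeneous sets. If one element of $\cS$ contains another of the same dimension, then they are equal.

Let $L\supset W$ be a closed subgroup with Lie algebra $\fl$, and let $o\in G/L$ be the base point. Fix a Riemannian metric on $G/L$, and near $o$ put
\[ \phi(q)=\max_{a\in\cA\cup\cA^{-1}}d(aq,q). \]
The zero set of $\phi$ may be singular, and it need not be an orbit of a centralizer. The next lemma deals with this.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item[\rm 1.] Every zero of $\phi$ close enough to $o$ has the form $gL$, with $g$ close to $e$ and $wgw^{-1}\in gL^0$ for all $w\in W$.
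\item[\rm 2.] There are $\kappa,C>0$ such that, for each $m$, all $q$ close enough to $o$ satisfy
\[ \PP\bigl(\phi(g_mq)<e^{\kappa m}\phi(q)\bigr)\le Ce^{-\kappa m}. \]
\item[\rm 3.] If $L$ is the stabilizer of $Y\in\cS$, then $gY\in\cS$ for every zero $gL$ of $\phi$ close enough to $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde G$ be the universal cover of $G^0$, and $\tilde L$ its connected subgroup with Lie algebra $\fl$. The group $H$ acts analytically on $\tilde G/\tilde L$ and fixes the base point. The map $\tilde G/\tilde L\to G/L$ is a $W$-equivariant local diffeomorphism.

Let $\cO$ be the Noetherian local ring of germs of analytic functions at $o$, and $\fm$ its maximal ideal. Pulling back by $\exp$ shows that each $\cO/\fm^j$ is a representation of $H$. Let $I$ be the ideal generated by all $f\circ a-f$, for $f\in\cO$ and $a\in\cA^{\pm1}$. It suffices to let $f$ run through local coordinates. So $\phi\asymp\max|f_i|$ near $o$, for any finite set of generators $f_i$ of $I$.

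By Zariski density, $H$ preserves $I+\fm^j$ and acts trivially on $\cO/(I+\fm^j)$. By Krull's intersection theorem $I=\bigcap_j(I+\fm^j)$. Hence $I$ is $H$-invariant, and it contains $f\circ h-f$ and $\partial f$ for all $h\in H$, $\partial\in\fh$ and $f\in\cO$. So the vector fields of $\fh$ vanish at all zeros of $\phi$ near $o$. These points of $\tilde G/\tilde L$ are therefore fixed by $H$, which proves (1).

By the Artin--Rees lemma, $M=I/\fm I$ is a subquotient of some $\cO/\fm^j$, and so is a representation of $H$. Choose generators $f_i$ of $I$ which lift a basis of $M$, and regard $F(q)=(f_i(q))_i$ as a vector of $M^*$. For each $h\in H$,
\[ F(hq)=hF(q)+o(|F(q)|)\qquad\text{as }q\to o. \]
If $\ell\in M^*$ is fixed by $H$, then for each $f\in\cO$ the map $h\mapsto\ell(f\circ h-f)$ is a homomorphism $H\to\RR$. It vanishes because $H$ is perfect, and so $\ell=0$. Thus (2) follows from Lemma~\ref{lem:expand}.

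For (3), let $\fk$ be the subalgebra generated by $\fh\fl$. It is an ideal of $\fl$, because $\fh\fl=\fh\fh\fl$ and $[v,\partial u]=\partial[v,u]-[\partial v,u]$. Lift $g$ to $\tilde G$, near $e$, and consider the cocycle $c(h)=g^{-1}h(g)\in\tilde L$. Modulo $\fk$, its differential is a homomorphism of Lie algebras $\theta:\fh\to\fl/\fk$ of small norm. As $\fh$ is perfect, we have $\|\theta\|\le C\|\theta\|^2$, and so $\theta=0$. Hence $c$ takes values in the connected group $K$ with Lie algebra $\fk$.

We have $g^{-1}wg=c(w)w$. So the ideal $\fk_g$, defined like $\fk$ for the action of $g^{-1}Wg$ on $\fl$, is contained in $\fk$. By semicontinuity of its dimension, $\fk_g=\fk$ for $g$ close to $e$.

Let $f\in L^2(Y)$ be invariant under $g^{-1}Wg$, and let $\fl_f\subset\fl$ be the Lie algebra of its stabilizer. By Mautner's lemma, $\fl_f$ contains every vector of $\fl$ which is contracted by a sequence in $g^{-1}Wg$. Thus the conjugated walk has no negative Lyapunov exponent on $\fl/\fl_f$. It has determinant one, so it has no positive exponent either, and it acts trivially by Lemma~\ref{lem:expand}. Therefore $\fl_f\supset\fk_g=\fk$. So $f$ is invariant under $K$, hence under $W$, and is constant.
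\end{proof}

Let $Y\in\cS$ have stabilizer $L$. For $r>0$ small enough for Lemma~\ref{lem:local}(1) and (3), let $\mathcal F_r$ be the set of zeros of $\phi$ in the open ball of radius $r$ about $o$. Put
\[ T_r(Y)=\bigcup_{gL\in\mathcal F_r}gY,\qquad\Sigma(x)=\{gL:x\in gY\}. \]
For $y\in Y$ with stabilizer $G_y$ we have $\Sigma(gy)=gG_yL/L$. Since $Y$ is closed, $\Sigma(x)$ is closed and discrete. It depends continuously and equivariantly on $x$. In particular:
\begin{equation}\label{eq:allr}
\text{if }x\in T_r(Y)\text{ for all }r>0,\text{ then }x\in Y.
\end{equation}
Also, the finite set $\Sigma(x)\cap\mathcal F_r$ is a $W$-invariant function of $x$. So a measure which is ergodic under a subgroup of $W$, and gives positive mass to $T_r(Y)$, lives on a single $gY$ with $gL\in\mathcal F_r$.

\begin{proposition}\label{prop:repel}
Let $\rho_j\to\rho$ be probability measures. Suppose either that all $\rho_j$ are $\Delta$-invariant, or that $\rho_j=\frac1{N_j}\sum_{n<N_j}\mu^{*n}*\delta_x$ with $N_j\to\infty$. If $\rho_j(T_r(Y))=0$ for all $j$, then $\rho(T_r(Y))=0$.
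\end{proposition}

\begin{proof}
For all but countably many $r$, the set of $y$ for which $\Sigma(y)$ contains a zero of $\phi$ at distance exactly $r$ from $o$ is $\rho$-null. By monotonicity it suffices to treat such $r$. Write $T=T_r(Y)$. Put
\[ \chi(q)=(r-d(q,o))^+,\qquad\psi=\chi\log^+(1/\phi),\qquad\Psi(x)=\max_{q\in\Sigma(x)}\psi(q), \]
where $\psi=0$ outside the open ball. The function $\Psi$ is finite off $T$. For $a\in\cA$ we have $\phi(aq)\asymp\phi(q)$ and $|\chi(aq)-\chi(q)|\le\phi(q)$. So $\psi$ and $\Psi$ change by a bounded amount in each step.

Let $f_s=(\Psi-s)^+$ and $u_{m,s}=P^mf_s-f_s$, so that $|u_{m,s}|\le Cm$ off $T$. In the invariant case $\int u_{m,s}\,d\rho_j=0$, as one sees by truncating $f_s$. In the other case the sum telescopes, and $\liminf_j\int u_{m,s}\,d\rho_j\ge0$. Let $u^*_{m,s}(y)$ be the upper limit of $u_{m,s}(x)$ as $x\to y$ with $x\notin T$. This function is bounded and upper semicontinuous, so in both cases
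\begin{equation}\label{eq:usc}
\int u^*_{m,s}\,d\rho\ge0.
\end{equation}

For $\rho$-almost every $y\notin T$, the function $\Psi$ is bounded near $y$. Hence $u^*_{m,s}(y)=0$ for large $s$.

Now let $y\in T$ be $\rho$-typical, and write $\Sigma(y)\cap\mathcal F_r=\{q_1,\dots,q_l\}$. As $x\to y$ we have $\Psi(x)\to\infty$. The maxima $\Psi(x)$ and $\Psi(g_mx)$ are then attained among the points $q_i'$ and $g_mq_i'$, where $q_i'\in\Sigma(x)$ tends to $q_i$. Moreover
\[ \psi(g_mq_i')-\psi(q_i')=-\chi(q_i)\log\frac{\phi(g_mq_i')}{\phi(q_i')}+o(1). \]
Apply Lemma~\ref{lem:local}(2) to the stabilizer of each $q_i$. We find $c(y)>0$ such that $u^*_{m,s}(y)\le-c(y)m$ for all large $m$ and all $s$.

In \eqref{eq:usc} let $s\to\infty$, divide by $m$, and let $m\to\infty$. Fatou's lemma gives $\rho(T)=0$.
\end{proof}

\begin{proposition}\label{prop:S}
\begin{enumerate}
\item[\rm 1.] If $Y_j\to Y$ in $\cS$, then for large $j$ we have $Y_j\subset g_jY\in\cS$, where $g_j\to e$ and the $g_j$ are as in Lemma~\ref{lem:local}(1).
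\item[\rm 2.] If moreover the $Y_j$ have dimension $d$ and bounded volume, then $\dim Y=d$ and $Y_j=g_jY$.
\item[\rm 3.] For compact $K$, the set of $Y\in\cS$ which meet $K$ is compact. There is a compact $K'$ such that every $Y\in\cS$ which meets $H[K]$ also meets $K'$.
\item[\rm 4.] $\cl{Wx}\in\cS$ for every $x\in X$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Proposition~\ref{prop:repel}, for each $r$ we have $\nu_{Y_j}(T_r(Y))>0$ for all large $j$. Now use ergodicity, as explained after \eqref{eq:allr}.

(2) Small balls of radius $s$ centred on $Y_j$, in a fixed compact set, have $\nu_{Y_j}$-measure at least $cs^d$. The same then holds for $\nu_Y$, so $\dim Y\le d$. Now use (1).

For the remaining parts we note a consequence of (1). Let $\rho$ be a $W$-invariant probability measure, and let $Y\in\cS$ belong to the support of its ergodic decomposition. Then
\begin{equation}\label{eq:charge}
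Y\subset\supp\rho\qquad\text{and}\qquad\rho(T_r(Y))>0\ \text{ for all }r.
\end{equation}

(3) If $Y$ meets $K$, almost every orbit in $Y$ meets a fixed compact neighbourhood $K_1$ of $K$. So $\nu_Y(H[K_1])=1$. By Proposition~\ref{prop:nondiv}, invariance and Fatou's lemma, these measures form a tight family. Suppose that $\nu_{Y_j}\to\rho$, with all $Y_j$ meeting $K$, and take any $Y$ as in \eqref{eq:charge}. Proposition~\ref{prop:repel} gives $Y_j\subset g_jY$ with $g_j\to e$. So $\supp\rho=Y$ for every such $Y$. Thus $\rho=\nu_Y$, and $Y$ meets $K$. The second assertion is immediate from Proposition~\ref{prop:nondiv}.

(4) Suppose first that $W=\Delta$. Let $\rho$ be a limit point of $\frac1N\sum_{n<N}\mu^{*n}*\delta_x$. It is a stationary probability measure by Proposition~\ref{prop:nondiv}, and it is invariant by Theorem~\ref{thm:walk}(1). Take any $Y$ as in \eqref{eq:charge}. Proposition~\ref{prop:repel} and \eqref{eq:allr} give $x\in Y$. As $Y\subset\supp\rho\subset\cl{\Delta x}$, we get $Y=\cl{\Delta x}$ and $\rho=\nu_Y$. \emph{This proves Theorem~\ref{thm:walk}(2).}

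In general, write $W$ as an increasing union of finitely generated groups $\Delta_j\supset\Delta$. By the case just treated, $Y_j=\cl{\Delta_jx}$ is homogeneous and $\Delta_j$-ergodic. The measures $\nu_{Y_j}$ are tight, as in (3), and a limit point $\rho$ is $W$-invariant. Take $Y$ as in \eqref{eq:charge}. By Proposition~\ref{prop:repel} and ergodicity, for each $r$ some $Y_j$ lies in $T_r(Y)$. So $x\in Y\subset\cl{Wx}$ by \eqref{eq:allr}, and hence $Y=\cl{Wx}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:closure}}

By Claim~\ref{claim:reduce}, $W$ is countable and admissible. Let $\cS$ be the space of the preceding section \emph{for the group $W_1$}. It is locally compact, and $W$ acts on it. For $Y\in\cS$, the vector $p_Y$ is fixed by $H_1$.

If $\sigma$ is a $W$-invariant Radon measure on $\cS$, then $\int\nu_Y\,d\sigma(Y)$ is locally finite by Proposition~\ref{prop:S}(3). Given a compact $\cK\subset\cS$, choose a compact $K\subset X$ with $\nu_Y(K)\ge1/2$ for all $Y\in\cK$. Then Corollary~\ref{cor:finite}(2) gives
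\begin{equation}\label{eq:fin}
\sigma(W\cK)<\infty .
\end{equation}

We divide the theorem into two propositions. The first treats the case where $W$ fixes $p_Y$, and the second reduces to that case.

\begin{proposition}\label{prop:fixed}
Let $Y\in\cS$, and suppose that $W$ fixes $p=p_Y$. Then the closure of $\bigcup_{w\in W}wY$ is a $W$-ergodic homogeneous set. Moreover, for each $w\in W$, every limit point of the measures $\frac1N\sum_{n<N}\delta_{w^nY}$ on $\cS$ has $Y$ in its support.
\end{proposition}

\begin{proof}
Let $L$ be the stabilizer of $Y$. Let $Q$, with Lie algebra $\fq$, be the identity component of the closed group
\[ \{g\in G: gp=p,\ \ wgw^{-1}\in gL^0\text{ for all }w\in W_1\}. \]
Then $L^0$ is normal in $Q$, the group $W$ normalizes $L^0$ and $Q$, and $H_1$ acts trivially on $\fq/\fl$. So the elements of $W$ are $\Ad$-unipotent in $W\ltimes(Q/L^0)$.

The set of $g\in Q$ with $gY\in\cS$ is open by Lemma~\ref{lem:local}(3), and closed by Proposition~\ref{prop:S}(3). So it is all of $Q$. Let $\cY=WQY\subset\cS$. If $Y_j\in\cY$ tend to $Y'\in\cS$, then Proposition~\ref{prop:S}(1) and (2) give $Y_j=g_jY'$ with $g_j\in Q$ and $g_j\to e$. Thus $\cY$ is closed, and its topology is that of a homogeneous space of $W\ltimes(Q/L^0)$ with discrete stabilizer. It may have infinite volume, so we shall find a suitable subspace of finite volume.

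Let $U$ be the normal subgroup of $Q$ generated by its $\Ad_G$-unipotent one-parameter subgroups.

\begin{claim}
We have $wgw^{-1}\in gU$ for all $w\in W$ and $g\in Q$.
\end{claim}

Let $\mathfrak j$ be the Lie algebra of $\Zcl(H\Ad Q)$, and let $\mathfrak j_u$ be the ideal spanned by its nilpotent elements. Then $\ad\fq$ is an ideal of $\mathfrak j$, and $\fh\subset\mathfrak j_u$. For $\partial\in\fh$ and $v\in\fq$, the element $\ad(\partial v)=[\partial,\ad v]$ lies in the ideal $\mathfrak j_u\cap\ad\fq$ of $\mathfrak j_u$. The radical of this ideal consists of nilpotent elements, and its Levi factor has no compact factor. So the ideal is spanned by nilpotent elements. Hence $\partial v$ lies in the Lie algebra of $U$, and the claim follows.

\begin{claim}
Let $\Lambda=Q\cap L$ and $\Lambda'=\cl{U\Lambda}$. Then $\Lambda'/\Lambda$ has a finite invariant measure.
\end{claim}

By Proposition~\ref{prop:S}(1) and (3), the union of the sets $gY$, for $g\in Q$, is closed in $X$. It consists of finitely many $Q$-orbits, permuted transitively by $W_1$. So $Qy$ is closed for $y\in Y$. By Theorem~\ref{thm:ratner}(2), $\cl{Uy}=My$ has a finite $M$-invariant measure, for some connected $M\subset Q$. An element of $Q$ which fixes $y$ preserves a component of $Y$, and hence preserves $Y$. So $gy\mapsto gY$ is well defined, and the orbit $MY$ in $\cY$ has a finite $M$-invariant measure. It is therefore closed, and equal to the closure of $UY$, which is $\Lambda'/\Lambda$. This proves the claim.

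\medskip
Let $W_0$ be the stabilizer in $W$ of the component $QY$ of $\cY$. By the first claim, $W_0$ acts on $Q/\Lambda'$ and commutes with $Q$. So it acts by right translations by elements of $N_Q(\Lambda')/\Lambda'$. Let $C/\Lambda'$ be the closure of the group of these elements. Since $C\supset U$, the group $W$ normalizes $C$. The set $\cY_1=WCY$ is closed in $\cY$, and $\cY_1\cap QY=CY$.

Combine right Haar measure on $C/\Lambda'$ with the invariant probability measures on the fibres of $C/\Lambda\to C/\Lambda'$. This gives a $W_0$-invariant Radon measure on $CY$, which extends to a $W$-invariant Radon measure $\sigma$ on $\cY_1$. The action of $W_0$ on $C/\Lambda'$ is minimal. So, for a suitable compact $\cK$, the set $W\cK$ contains at least half of every fibre. By \eqref{eq:fin}, $\sigma$ is finite. Hence $C/\Lambda'$ is compact and $\sigma$ is $C$-invariant.

Thus $\cY_1$ is a homogeneous space of finite volume for $W\ltimes(C/L^0)$. The last assertion of the proposition now follows from Theorem~\ref{thm:ratner}(3). By Theorem~\ref{thm:shah}, the closure of $WY$ in $\cY_1$ is an orbit of a group $F\supset W$, and it has a locally finite $F$-invariant measure which is $W$-ergodic. This measure is finite by \eqref{eq:fin}.

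Its barycentre on $X$ is $W$-ergodic, since $W_1$ is ergodic on each element of $\cS$. It is invariant under the subgroup of $G$ corresponding to $F$. That subgroup contains $W_1L^0$, which is transitive on $Y$, so the barycentre lives on one of its orbits. Its support is the closure of $\bigcup_w wY$.
\end{proof}

\begin{proposition}\label{prop:DM}
Let $Y_0\in\cS$ and $w\in W$. There is $Y'\in\cS$ such that $wp_{Y'}=p_{Y'}$ and
\[ Y_0\subset Y'\subset\cl{\textstyle\bigcup_{n\ge0}w^nY_0}. \]
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:finite}(1) and Proposition~\ref{prop:S}(3), the measures $\frac1N\sum_{n<N}\delta_{w^nY_0}$ converge, along some sequence of $N$, to a probability measure $\eta$ on $\cS$. We consider only these $N$. Let $d$ be the least dimension which occurs with positive $\eta$-measure.

Let $\cZ(s,t)$ be the set of elements of $\cS$ which are contained in an element of dimension $d$ with volume in $[s,t]$. It is closed by Proposition~\ref{prop:S}(1)--(3). By the choice of $d$, almost every element of $\cZ(s,t)$ has itself volume at least $s$. So
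\begin{equation}\label{eq:tail}
\sup_t\eta(\cZ(s,t))\to0\qquad(s\to\infty).
\end{equation}
By Proposition~\ref{prop:S}(1), $\cZ(0,R_0)$ is a neighbourhood of every $d$-dimensional element of volume less than $R_0$. So there are $R_0,c>0$ such that, for large $N$, at least $cN$ integers $n<N$ satisfy $w^nY_0\in\cZ(0,R_0)$.

Write $\Ad w\in H_1u_1$, with $\{u_t\}$ unipotent. For each of these $n$ choose $Y_n\supset Y_0$ in $\cS$, of dimension $d$, with $\vol(w^nY_n)\le R_0$. Put $P_n(t)=|u_tp_{Y_n}|$. Then $P_n^2$ is a polynomial of bounded degree, and $P_n(j)=\vol(w^jY_n)$ for $j\in\ZZ$. The ratio $P_n(t+s)/P_n(t)$ is uniformly bounded for $|s|\le1$.

Let $R$ be large. Suppose that, for all large $N$, each $P_n$ exceeds $R$ somewhere on $[0,N]$. Then $n$ is an endpoint of an interval $I_n\subset[0,N]$, of length at least $1$, on which $\max P_n=R$. We have $P_n\ge R/C$ on at least half of $I_n$, where $C$ depends only on the degree. The union of the $I_n$ has measure at least $cN/2$, so some disjoint subfamily has total length at least $cN/6$. Taking integer parts, we find at least $cN/12$ integers $j<N$ with $w^jY_0\in\cZ(R/C',C'R)$, where $C'$ does not depend on $R$. For large $R$ this contradicts \eqref{eq:tail}.

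So for infinitely many $N$, some $P_n$ is at most $R$ on all of $[0,N]$. By Proposition~\ref{prop:S}, a limit of the corresponding $Y_n$ is an element $Y'\supset Y_0$ of dimension $d$ for which $u_tp_{Y'}$ is bounded on $t\ge0$. This polynomial is constant, and so $wp_{Y'}=p_{Y'}$.

Now pass to a limit distribution of the pairs $(w^nY_0,w^nY')$. The sets $w^nY'$ have constant volume, so this distribution lives on pairs $Y_1\subset Y_2$ with $\dim Y_2=d$. Its first marginal is $\eta$, so $Y_1=Y_2$ almost surely. Thus $\eta$ is also a limit distribution of $w^nY'$. Apply Proposition~\ref{prop:fixed} to the admissible group generated by $W_1$ and $w$. It gives $Y'\in\supp\eta$. Hence $Y'$ is a limit of sets $w^nY_0$.
\end{proof}

\noindent{\bf Completion of the proof of the theorem.}
Let $x\in X$. By Proposition~\ref{prop:S}(4) there is $Y\in\cS$ with $x\in Y\subset\cl{Wx}$. Choose one of maximal dimension. For each $w\in W$, the set $Y'$ given by Proposition~\ref{prop:DM} for $Y_0=Y$ must equal $Y$. So $W$ fixes $p_Y$. By Proposition~\ref{prop:fixed}, $\cl{Wx}=\cl{\bigcup_wwY}$ is a $W$-ergodic homogeneous set. Take $F$ to be its stabilizer. \qed

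\section{Some Consequences}

\subsection*{Proof of Corollary~\ref{cor:main}}

For (1), the point $e\Gamma$ is isolated in its orbit closure. By Theorem~\ref{thm:closure} this closure is a homogeneous set of finite volume, so it is a finite set.

For (2), take $G=\GL_n(\ZZ)\ltimes\RR^n$ and $\Gamma=\GL_n(\ZZ)\ltimes\ZZ^n$. The preimage of $W$ in $G$ is of unipotent type. The components of a homogeneous subset of $G/\Gamma$ are translates of a single subtorus. Now apply Theorems~\ref{thm:measure} and \ref{thm:closure}. \qed

\end{document}
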